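\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}
\setlist[enumerate,1]{label=(\arabic*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\hh}{\mathsf{h}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Finite area of the interface at all times for the parabolic obstacle problem, with an application to cell polarization}
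\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the parabolic obstacle problem $\partial_tu-\Delta u=-fH(u)$ in arbitrary dimension, where $f$ is positive, continuous, and analytic in space. No sign condition is imposed on $\partial_tu$. We prove that for every local solution and at every time the interface $\partial\{u(\cdot,t)>0\}$ is rectifiable and has locally finite Minkowski content, with a bound that is locally uniform in time. Moreover, the positivity set is H\"older continuous in measure, except at isolated times at which the solution collapses on the whole domain. Both statements fail if $f$ is merely smooth. As an application we show that in a mass conserving model for cell polarization with an analytic signal the interface is rectifiable at every positive time, for arbitrary initial data.
\end{abstract}

\tableofcontents

\section{Introduction}

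\subsection{Background}

The subject of this paper is the size of the interface, at a fixed time, in parabolic obstacle problems whose solutions are not monotone in time. Our motivation is a model for cell polarization that was obtained in \cite{NRV20,LNRV21} from a bulk-surface reaction-diffusion system.

Let the cell membrane be a closed connected surface $\Gamma$, let $g\colon\Gamma\to(0,1)$ be a chemical signal and let $H$ be the characteristic function of $(0,\infty)$. The protein density $u\geq0$ solves
\begin{gather}
\partial_tu-\Delta u=-\Big(1-\frac{g}{\lambda(t)}\Big)H(u),\qquad u(\cdot,0)=u_0,\label{eq:cell1}\\
\lambda(t)=\fint_{\Omega(t)}g,\qquad g\leq\lambda(t)\ \text{ a.e. in }\Gamma\setminus\Omega(t),\label{eq:cell2}
\end{gather}
where here and throughout
\[
\Omega(t):=\{u(\cdot,t)>0\}.
\]
The multiplier $\lambda$ keeps the mass of $u$ constant. Since it depends on $\Omega(t)$, the regularity of the equation is tied to that of the interface $\partial\Omega(t)$.

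Logioti, Niethammer, R\"oger and Vel\'azquez \cite{LNRV23} proved that, for regular data, $\Omega$ and $\lambda$ are continuous at $t=0$ under a non-degeneracy and a non-fattening condition,
\begin{equation}\label{eq:cond}
g<\lambda(0)\ \text{ on }\{u_0=0\}\qquad\text{and}\qquad\calH^2(\partial\Omega(0))=0 .
\end{equation}
In \cite{LNRV24} they obtained continuity at all times for axisymmetric monotone data; see \cite{FNV26,NRV26} for the regime of small mass. They also constructed in \cite{LNRV24} initial measures on the line for which $|\Omega(t)|$ oscillates as $t\to0$. They did this both for a nonlocal problem and for the classical obstacle problem
\begin{equation}\label{eq:ob}
\partial_tu-\Delta u=-fH(u),\qquad u\geq0,
\end{equation}
with $f=1$. Their initial data have structure on infinitely many scales, and one would like to know whether the evolution itself can create a fractal or fat interface at a later time.

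To our knowledge this has not been settled even for $f=1$. In the elliptic obstacle problem the interface has finite area \cite{BK74,Caf81}, but the parabolic version of the argument controls only a time average. For solutions that are nondecreasing in time the interfaces are porous \cite{Sha03}, and the fine results on the singular set in \cite{FRS24,MR26} also rely on this monotonicity. The general theory \cite{CPS04,LM15} allows singular points with blow-up $-t$. It places them on a graph $t=t(x)$, which is no restriction within a single time slice.

The closest earlier work is that of Engelstein, Kim and Munoz \cite{EKM25} on the supercooled Stefan problem, which is the case $f=1$, $\partial_tu\leq0$. They show that in $\R^n$ the singular set has parabolic dimension at most $n-1$, apart from a set of points of infinite order. That set occurs only at a zero-dimensional set of times. For solutions in the whole space they prove that it is empty unless $u=(t_0-t)_+$.

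In this paper we answer the question for all local solutions of \eqref{eq:ob}, with $f>0$ continuous and analytic in space. Our main result, Theorem \ref{thm:main}, states that every interface is rectifiable and that
\[
\sup_{t\in J'}\calH^{n-1}\big(\partial\Omega(t)\cap\Gamma'\big)<\infty
\]
for all compact sets $\Gamma'$ in space and $J'$ in time. The same holds for the Minkowski content. In addition, $t\mapsto\Omega(t)$ is H\"older continuous in measure, except when the solution disappears on the whole connected domain at once. For \eqref{eq:cell1}--\eqref{eq:cell2} with analytic data we deduce that the second condition in \eqref{eq:cond} holds automatically at every positive time.

Near a point with blow-up $-t$ the interface resembles the nodal set of a caloric function, which may vanish to high order. Theorem \ref{thm:main} is therefore a free boundary counterpart of the nodal set estimates of Lin \cite{Lin91} and of Huang and Jiang \cite{HJ24}. As in the work of Focardi and Spadaro \cite{FS18} on the thin obstacle problem, we use the Reifenberg theorem and the covering strategy of Naber and Valtorta \cite{NV17}. The main point is to treat all types of singular points together. We show that the Gaussian density of the contact set is summable over the singular scales. As a consequence, the Taylor coefficients of a caloric smoothing of the solution satisfy a diagonal system of ordinary differential equations, up to square integrable errors.

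First we collect some known facts. In Section \ref{sec:uc} we prove a unique continuation property on time slices. Section \ref{sec:main} contains the main theorem and its proof. In Section \ref{sec:cell} we return to the two problems studied in \cite{LNRV24}.

\subsection{Preliminaries}

\begin{assumption}\label{ass}
The set $\Gamma$ is a connected real analytic Riemannian manifold of dimension $n$, not necessarily complete, and $J$ is an interval $(T_1,T_2)$ or $(T_1,T_2]$. The function $f$ is measurable on $\Gamma\times J$. Locally in $\Gamma\times J$, in analytic coordinates, there is $\Lambda\geq1$ with
\begin{equation}\label{eq:f}
f\geq\Lambda^{-1},\qquad|\partial_x^\alpha f|\leq\Lambda^{|\alpha|+1}\alpha!\quad\text{for all }\alpha .
\end{equation}
The function $u$ is locally in $W^{2,1}_q$ for all $q<\infty$ and solves \eqref{eq:ob} almost everywhere in $\Gamma\times J$.
\end{assumption}

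The basic example is a domain $\Gamma\subset\R^n$ with $f=1$. By adding a variable we may assume $n\geq2$.

\begin{remark}[Local setting]\label{rem:local}
Fix $x_*\in\Gamma$ and $T\in J$. Choose analytic coordinates centered at $x_*$ in which the metric $(a_{ij})$ is Euclidean at the origin, and magnify by a parabolic rescaling. Then the following holds for every \emph{base time} $t_0\in J$ near $T$, once $t_0$ is shifted to $0$.

Equation \eqref{eq:ob}, the bounds \eqref{eq:f} and $u\leq\Lambda$ hold in $B_4\times(-16,0]$, with $\Lambda$ independent of $t_0$. The squared Riemannian distance $d^2$ is smooth on $\overline B_4\times\overline B_4$. The eigenvalues of $(a_{ij})$ and the quotient $d(x,y)^2/|x-y|^2$ lie in $[0.99,1.01]$.
\end{remark}

In this setting balls are Euclidean, and constants $C,c>0$ may depend on $n$, $\Lambda$ and the metric. We write
\[
Q_r(x)=B_r(x)\times(-r^2,0],\qquad u_{x,r}(y,t)=r^{-2}u(x+ry,r^2t).
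\]
We extend the metric smoothly to a large torus, keeping the eigenvalue bounds, and denote its heat kernel by $K$. By \cite{LY86,Hsu99},
\begin{equation}\label{eq:K}
|\partial_y^\alpha K(y,z,s)|\leq C_\alpha s^{-\frac{n+|\alpha|}2}e^{-\frac{2|y-z|^2}{9s}}\qquad\text{for }y,z\in B_4,\ 0<s\leq1 .
\end{equation}
The next lemma is standard, compare \cite{CPS04}. We include a proof since $f$ is only measurable in time.

\begin{lemma}[Regularity and non-degeneracy]\label{lem:reg}
In the local setting the following holds.
\begin{enumerate}
\item $|\partial_tu|+|D^2u|\leq C$ in $B_3\times(-9,0]$. This does not require the lower bound on $f$.
\item There is $\theta>0$ with the following property. If $u\leq\theta(|y-x|^2+t_2-t)$ on the parabolic boundary of a cylinder $B\times(t_1,t_2]\subset B_4\times(-16,0]$ with $x\in B$, then $u(x,t_2)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a space-time point $z$ with $u(z)>0$ let $M(r)$ be the supremum of $u$ over the backward cylinder of radius $r\leq1$ at $z$. We claim that $M(r)\leq C(u(z)+r^2)$.

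Otherwise, along a sequence of solutions and points, the maximum over $r$ of $M(r)/(u(z)+r^2)$ tends to infinity. It is attained at radii $r_j\to0$. Rescale by $r_j$ and divide by $M(r_j)$. The resulting functions are bounded by $R^2$ on $Q_R$ for $1\leq R\leq1/r_j$. Their right-hand sides and their values at the origin tend to zero. A limit is a nonnegative ancient caloric function that vanishes at the origin and has supremum $1$ on $Q_1$. This contradicts the strong maximum principle.

Now rescale at $z$ with $r^2=u(z)/\Lambda$. The rescaled solution is bounded on $Q_1$ and equals $\Lambda$ at the origin. By H\"older estimates it is positive on some $Q_c$. There the equation is linear and can be differentiated in $x$, so $W^{2,1}_q$ estimates bound $D^2u(z)$. On $\{u=0\}$ we have $D^2u=0$ almost everywhere. The equation then bounds $\partial_tu$.

(2) Choose $\theta$ such that $(\partial_t-\Delta)\theta(|y-x|^2-t)\geq-\frac1{2\Lambda}$ and apply the maximum principle in $\{u>0\}$.
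\end{proof}

For $x\in B_1$ and $r\leq1$ the lemma gives
\begin{gather}
\sup_{Q_r(x)}u\geq\theta r^2\qquad\text{if }x\in\overline{\Omega(0)},\label{eq:nondeg}\\
u(\cdot,t_1)=0\text{ in }B_r(x)\quad\Longrightarrow\quad u(x,t)=0\text{ for }t_1\leq t\leq t_1+cr^2,\label{eq:forward}
\end{gather}
where in \eqref{eq:forward} all times lie in $(-9,0]$.

\begin{lemma}[Ancient solutions, \cite{Wei99,CPS04}]\label{lem:ancient}
Let $U$ solve \eqref{eq:ob} in $\R^n\times(-\infty,0]$ with a constant metric and a constant $f>0$. Suppose that $\partial_tU$ and $D^2U$ are bounded, that $U(z,0)=0$ and that $\sup_{Q_r(z)}U\geq\theta r^2$ for all $r$. Then one of the following holds.
\begin{enumerate}
\item $U=\frac12(y-z)\cdot A(y-z)-mt$ with $A\geq0$ and $m\geq0$.
\item Along a sequence $r\to0$ the functions $U_{z,r}$ converge to a half-space solution $a(y\cdot\nu)_+^2$, with $a>0$ and $|\nu|=1$.
\end{enumerate}
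\end{lemma}

\begin{proof}
The Weiss energy at $(z,0)$ is bounded and nondecreasing in the radius, and it is constant only for homogeneous solutions. Hence blow-ups and blow-downs are homogeneous. By \cite[Lemmas 6.2 and 6.3]{CPS04} a nonzero homogeneous solution is a half-space solution or a polynomial, and the polynomials all have the same, maximal, energy. So if a blow-up is a polynomial, the energy is constant and $U$ is that polynomial.
\end{proof}

For a finite measure $\mu$ on $\R^n$ let
\[
D_\mu(x,r)=\inf_{L}\,r^{-n-1}\int_{B_r(x)}\dist(y,L)^2\,d\mu(y),
\]
where $L$ ranges over affine hyperplanes. By rectifiable we mean countably $\calH^{n-1}$-rectifiable.

\begin{theorem}[{\cite[Theorem 3.4]{NV17}, \cite[Corollary 1.3]{AT15}}]\label{thm:reif}
There are constants $c_n,C_n>0$ such that the following holds.
\begin{enumerate}
\item Let $B_{s_i}(x_i)$ be disjoint balls with $x_i\in B_1$ and $s_i\leq1$, and let $\mu=\sum s_i^{n-1}\delta_{x_i}$. If
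\[
\int_{B_r(z)}\int_0^rD_\mu(x,s)\,\frac{ds}s\,d\mu(x)\leq c_nr^{n-1}\qquad\text{for all }B_r(z)\subset B_2,
\]
then $\mu(B_1)\leq C_n$.
\item Let $X$ be a Borel set of finite $\calH^{n-1}$ measure and $\mu=\calH^{n-1}|_X$. If $\int_0^1D_\mu(x,s)\frac{ds}s<\infty$ for $\mu$-almost every $x$, then $X$ is rectifiable.
\end{enumerate}
\end{theorem}

\section{Unique continuation on time slices}\label{sec:uc}

In this section we work in the local setting. We compare $u$ with a function $p$ that almost solves the equation and vanishes identically at $t=0$. For $f=1$ this is $p=-t$. In general we use the terms
\[
p_j(x,t)=\int_t^0\frac{(t-s)^j}{j!}\Delta^jf(x,s)\,ds
\]
of the formal backward solution. This is the only place where the proof of Theorem \ref{thm:main} uses analyticity.

\subsection{An approximate solution}

\begin{lemma}\label{lem:p}
There are $s_*>0$ and a function $p$ on $B_3\times[-s_*,0]$ such that
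\[
|(\partial_t-\Delta)p+f|\leq Ce^{-c/|t|},\qquad p\geq c|t|,\qquad p+|\nabla p|+|D^2p|\leq C|t|,
\]
and $p=\sum_{j\leq k}p_j+O(|t|^{k+2})$ for every $k\geq0$.
\end{lemma}

\begin{proof}
Cauchy estimates give $|\partial^\alpha\Delta^jf|\leq C_1^{j+1}(2j)!$ in $B_3$ for $|\alpha|\leq2$. Hence
\[
|\partial^\alpha p_j|\leq C_1|t|(2C_1j|t|)^j .
\]
Let $0\leq\psi\leq1$ be smooth with $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[1,\infty)$. Put $\psi_j(t)=\psi(8C_1j|t|)$ and $p=\sum_{j\geq0}\psi_jp_j$. On the support of $\psi_j$ we have $2C_1j|t|\leq\frac14$. This gives the upper bounds and the expansion, and the lower bound follows from $p_0\geq|t|/\Lambda$.

Since $\partial_tp_0=-f$ and $\partial_tp_{j+1}=\Delta p_j$,
\[
(\partial_t-\Delta)p+f=\sum_j\big(\psi_j'p_j+(\psi_{j+1}-\psi_j)\Delta p_j\big).
\]
Only terms with $j+1\geq(16C_1|t|)^{-1}$ are nonzero, and each is bounded by $C(1+j)4^{-j}$.
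\end{proof}

Fix $\zeta\in C_c^\infty(B_3)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_2$. Let $\chi$ be the characteristic function of $\{u=0\}\cap\{|x|<2\}$, and set
\[
v=\zeta(u-p),\qquad S(x,r)=\sup_{Q_r(x)\cap\{t\geq-s_*\}}|v| .
\]
Then $v$, $\nabla v$, $D^2v$ and $\partial_tv$ are bounded, and
\begin{gather}
(\partial_t-\Delta)v=f\chi+E,\qquad|E|\leq Ce^{-c/|t|}+C\mathbf 1_{B_3\setminus B_2},\label{eq:v}\\
v=-p\leq-c|t|\quad\text{where }\chi=1 .\label{eq:sign}
\end{gather}
In particular $(\partial_t-\Delta)|v|\leq|E|$. Duhamel's formula and \eqref{eq:K} then give, for $x\in B_1$ and small $r$,
\begin{equation}\label{eq:sup}
S(x,r)\leq C\int|v(x+ry,-2r^2)|e^{-|y|^2/10}\,dy+Ce^{-c/r^2}.
\end{equation}

\begin{proposition}\label{prop:uc}
Exactly one of the following holds.
\begin{enumerate}
\item $|u-p|\leq Ce^{-c/|t|}$ in $B_1\times(-s_*,0)$.
\item There is an integer $N\geq2$ such that for all $x\in\overline B_{1/2}$, $0<r\leq1$ and $R\geq1$
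\begin{equation}\label{eq:doub}
S(x,Rr)\leq NR^NS(x,r),\qquad S(x,r)\geq r^N/N .
\end{equation}
\end{enumerate}
If the second alternative holds for one base time, then it holds, with a common $N$, for all nearby base times.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:uc}}

We use Poon's frequency function \cite{Poo96}, which was applied to obstacle problems in \cite{FRS24,EKM25}. The way in which the exponentially small errors are absorbed is inspired by the linear theory of Escauriaza, Fern\'andez and Vessella \cite{EFV06}.

Fix $x\in B_1$ and write $s=-t$, $d=d(x,\cdot)$, $G=s^{-n/2}e^{-d^2/4s}$ and $\varphi=\log G$. In this proof gradients and integrals are Riemannian. Let $\langle\cdot,\cdot\rangle$ be the scalar product with weight $G$ at time $t$, and define
\[
\hh_x(s)=\langle v,v\rangle,\qquad\phi=\frac{s\langle\nabla v,\nabla v\rangle}{\hh_x},\qquad L=\log\frac{C_0}{\hh_x},
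\]
where $C_0$ is so large that $L\geq1$. We drop the index $x$ when it is fixed.

\medskip
{\bf Step 1:} Let a prime denote the derivative with respect to $\tau=-\log s$. We claim that there are $c_1>0$ and $C_2\geq1$ such that, almost everywhere on $\{sL\leq c_1\}$,
\begin{equation}\label{eq:ode}
|L'-2\phi|\leq C_2,\qquad\text{and}\qquad\phi'\leq C_2\,sL\,\phi\quad\text{if }\phi\geq C_2 .
\end{equation}
The Hessian of $d^2/2$ equals the metric up to $O(d^2)$. Hence
\[
(\partial_t+\Delta)G=O(d^2/s)\,G,\qquad\nabla^2\varphi=-\frac{\mathrm{Id}}{2s}+O(d^2/s).
\]
For $w=v^2$ and for $w=|\nabla v|^2$, splitting the integral at $d^2=8sL$ gives
\[
\int\frac{d^2}s\,wG\leq8L\int wG+Ce^{-L}\leq8L\int wG+C\hh .
\]
Put $Yv=\partial_tv+\nabla\varphi\cdot\nabla v$ and $\calL v=\Delta v+\nabla\varphi\cdot\nabla v$. Then $\phi\hh=-s\langle v,\calL v\rangle$, and integration by parts yields
\begin{align*}
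\frac d{dt}\hh&=2\langle v,Yv\rangle+O(L\hh),\\
\frac d{dt}(\phi\hh)&=-2s\langle\calL v,Yv\rangle+O\big((L\phi+1)\hh\big).
\end{align*}
The underlying identities involve no derivatives beyond $\partial_tv$ and $D^2v$, so they extend from smooth functions to $v$ by approximation.

We have $Yv=\calL v+f\chi+E$. By \eqref{eq:sign}, $|vf\chi|\leq Cv^2/s$. Moreover $\langle E,E\rangle\leq Ce^{-c/s}\leq C\hh$ if $sL\leq c_1$ and $c_1$ is small. The first identity now gives the first part of \eqref{eq:ode}.

The function $W=\calL v+\phi v/s$ is orthogonal to $v$. Therefore
\[
\hh\frac{d\phi}{dt}=-2s\langle W,W+f\chi+E\rangle+O\big((L\phi+1)\hh\big).
\]
Where $\chi=0$ we use $W(W+E)\geq-E^2/4$. Almost everywhere on $\{\chi=1\}$, Lemma \ref{lem:p} gives
\[
W=-\calL p-\phi p/s\leq C-c\phi .
\]
If $\phi$ is large, both $W$ and $W+f\chi+E$ are negative there, so their product is positive. This proves the second part of \eqref{eq:ode}.

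\medskip
{\bf Step 2:} Let $\delta=\frac1{200}\min\{c_1,1/C_2\}$ and $\bar s=\min\{s_*/3,\delta/C_2\}$. Suppose that
\begin{equation}\label{eq:start}
L(s_0)<\delta/s_0\qquad\text{for some }s_0\in(0,\bar s],
\end{equation}
and put $M=2\delta/s_0\geq2C_2$. We show that
\begin{equation}\label{eq:hdoub}
\hh(\tilde s)\leq(\tilde s/s)^{5M}\hh(s)\qquad\text{for }0<s\leq\tilde s\leq s_0 .
\end{equation}
Since $L'\geq-C_2$, a continuity argument gives $L\leq M$ and $sL<c_1$ on $[s_0,es_0]$. Integrating $2\phi\leq L'+C_2$ over this interval we find a point $s_1$ in it with $\phi(s_1)\leq M$.

Let $\sigma=\log(s_1/s)\geq0$. As long as $\phi\leq2M$ and $sL\leq c_1$ we have $L'\leq5M$, and hence
\[
sL\leq6\delta(1+5\sigma)e^{-\sigma}.
\]
Thus $sL\leq30\delta<c_1$ and $\int C_2\,sL\,d\tau\leq36C_2\delta<\log2$. By \eqref{eq:ode}, $\phi$ stays strictly below $2M$. So both conditions persist for all $s\leq s_1$, and $L'\leq5M$ gives \eqref{eq:hdoub}.

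\medskip
{\bf Step 3:} We deduce \eqref{eq:doub} at $x$ from \eqref{eq:start}, with $N$ depending only on $s_0$ and the structural constants. By \eqref{eq:sup} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sup2}
S(x,r)\leq C\hh(2r^2)^{1/2}+Ce^{-c/r^2}.
\end{equation}
In the rest of this step constants may depend on $s_0$. From \eqref{eq:hdoub} we get $\hh(s)\geq cs^{5M}$, and then
\[
S(x,Rr)\leq CR^{5M}\hh(r^2)^{1/2}\qquad\text{for }r^2\leq s_0,\ R\geq1 .
\]
This bounds the Gaussian tail of $\hh(r^2)$, so that $\hh(r^2)\leq CS(x,R_0r)^2+\frac12\hh(r^2)$ for some large $R_0$. Replacing $r$ by $r/R_0$ and using \eqref{eq:hdoub} once more we obtain $\hh(r^2)\leq CS(x,r)^2$. This gives \eqref{eq:doub} for $r^2\leq s_0$. For larger $r$ it follows because $S$ is bounded and monotone.

\medskip
{\bf Step 4:} The set of $x\in B_1$ satisfying \eqref{eq:start} is open. We show that its complement is open as well. If \eqref{eq:start} fails at $x$, then $\hh_x(s)\leq C_0e^{-\delta/s}$ for all $s\leq\bar s$, and so
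\[
\int_{B_{\sqrt\delta}(x)}v(\cdot,-s)^2\leq Ce^{-\delta/2s}.
\]
Hence $\hh_y(s)\leq Ce^{-c/s}$ for $|y-x|<\sqrt\delta/2$. This is incompatible with \eqref{eq:hdoub}, so \eqref{eq:start} fails at $y$.

If \eqref{eq:start} fails on all of $B_1$, then \eqref{eq:sup2} yields the first alternative. Otherwise it holds on all of $B_1$. For fixed $s_0$ the quantity $\hh_x(s_0)$ is continuous in $x$ and in the base time. Thus finitely many values $s_0$ serve all $x\in\overline B_{1/2}$ and all nearby base times, and Step 3 concludes the proof. \qed

\section{Finite area of the interface at all times}\label{sec:main}

We call $T\in J$ a \emph{collapse time} if for every compact $\Gamma'\subset\Gamma$ there is $h>0$ such that
\[
u>0\ \text{ on }\Gamma'\times(T-h,T)\qquad\text{and}\qquad u=0\ \text{ on }\Gamma'\times\big([T,T+h)\cap J\big).
\]
The simplest example is $u=(T-t)_+$. Our main result is the following.

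\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass} holds. Let $T\in J$ be such that $f(\cdot,t)\to f(\cdot,T)$ locally uniformly as $t\to T$, and let $\Gamma'\subset\Gamma$ be compact. Then there are $C,\gamma>0$ and a neighborhood $J'$ of $T$ in $J$ with the following properties.
\begin{enumerate}
\item For every $t\in J'$ the set $\partial\Omega(t)\cap\Gamma'$ is rectifiable. For each $r\in(0,1]$ it can be covered by $Cr^{1-n}$ balls of radius $r$, and
\begin{equation}\label{eq:area}
\calH^{n-1}\big(\partial\Omega(t)\cap\Gamma'\big)\leq C .
\end{equation}
\item If $T$ is not a collapse time, then
\begin{equation}\label{eq:holder}
\big|\big(\Omega(t_1)\triangle\Omega(t_2)\big)\cap\Gamma'\big|\leq C|t_1-t_2|^\gamma\qquad\text{for all }t_1,t_2\in J'.
\end{equation}
\end{enumerate}
In particular, if $f$ is continuous, then item (1) holds uniformly on compact subsets of $J$, and the collapse times have no accumulation point in $J$.
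\end{theorem}

\begin{remark}[Sharpness]
Both items fail for smooth $f$. Let $Z$ be any closed subset of a flat torus, and let $h\geq0$ be smooth with zero set $Z$ and $|\Delta h|<1$. For $t\leq0$ the function $u=h-t$ solves \eqref{eq:ob} with $f=1+\Delta h$. At $t=0$ the positivity set loses $Z$, and the interface is $\partial Z$.

Even for $f=1$ the constant in \eqref{eq:area} is not controlled by $\sup u$. The solutions
\[
k^{-2}e^{-k^2}\big(1+e^{-k^2t}\cos kx_1\big)-t,\qquad-1\leq t\leq0,
\]
are uniformly bounded, and their interfaces at $t=0$ consist of hyperplanes at distance $2\pi/k$.
\end{remark}

We prove Theorem \ref{thm:main} in Section \ref{sec:proof}. Until then we work in the local setting, assume \eqref{eq:doub}, and let constants depend on $N$. We set
\[
\calI=\partial\Omega(0)\cap\overline B_{1/2}.
\]
We use two small parameters, $\eta$ and $\omega\leq\eta^2$, and suppose that
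\begin{equation}\label{eq:osc}
0<r_0\leq\omega,\qquad|f(x,t)-f(x,0)|\leq\omega\quad\text{for }x\in B_4,\ -r_0\leq t\leq0 .
\end{equation}
Unless stated otherwise, constants do not depend on $\eta$, $\omega$, $r_0$.

Several proofs use sequences of solutions with the same $\Lambda$, $N$ and metric, and with $\omega\to0$. We omit the index on $u$ and $f$ and pass freely to subsequences. Suppose that $x_j\in\overline B_{1/2}$, that $r_j\leq r_0$ and that $u_{x_j,r_j}(0,0)$ is bounded. By Lemma \ref{lem:reg} and \eqref{eq:osc}, the functions $u_{x_j,r_j}$ and their gradients then converge locally uniformly. The limit is an ancient solution $U$ with constant coefficients and bounded $\partial_tU$, $D^2U$.

\subsection{Quadratic scales}

For $x\in\overline B_{1/2}$ and a symmetric matrix $A$ let
\[
q_A(y,t)=\tfrac12y\cdot Ay+\big(a^{ij}(x)A_{ij}-f(x,0)\big)t .
\]
A scale $r\leq r_0$ is \emph{$\eta$-quadratic at $x$} if
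\[
|u_{x,r}-q_A|\leq\eta\quad\text{in }Q_{1/\eta}\qquad\text{for some }A .
\]
By Lemma \ref{lem:reg} we then have $|A|\leq C$. For $x\in\calI$ let $\rho(x)$ be the supremum of the scales in $(0,r_0]$ that are not $\eta$-quadratic at $x$, and let $\rho(x)=0$ if there are none.

First we show that below the scale $\rho$ the interface is a graph. The proof uses Caffarelli's directional monotonicity argument \cite{Caf98}.

\begin{lemma}\label{lem:rho}
For every small $\eta$ there is $c_\eta>0$ such that the following holds if $\omega\leq c_\eta$. Let $x,z\in\calI$ with $\rho(x)>0$ and $|x-z|\leq5\rho(x)$. Then $\rho(z)\geq c_\eta\rho(x)$, and $\calI\cap B_{c_\eta\rho(x)}(z)$ lies on the graph of a $1$-Lipschitz function over a hyperplane.
\end{lemma}

\begin{proof}
Suppose that the claim fails for $c_\eta=1/j$ at points $x_j,z_j$. Choose a scale $r_j\in[\rho(x_j)/2,\rho(x_j)]$ that is not $\eta$-quadratic at $x_j$. Let $u_{x_j,r_j}\to U$ and $(z_j-x_j)/r_j\to z$. By \eqref{eq:nondeg}, Lemma \ref{lem:ancient} applies at $z$.

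In its first case $U(0,0)=0$ and $A\geq0$ force $Az=0$. Then $r_j$ would be $\eta$-quadratic at $x_j$ for large $j$. So the second case holds. For a suitable fixed $\kappa>0$ and large $j$, the function $\tilde u=u_{z_j,\kappa r_j}$ is therefore as close as we wish to $a(y\cdot\nu)_+^2$ on $\overline Q_1$, together with its gradient. Here $a\geq\frac1{3\Lambda}$. Since each $q_A$ is even in $y$ and $\eta$ is small, the scale $\kappa r_j$ is not $\eta$-quadratic at $z_j$. Hence $\rho(z_j)\geq\kappa r_j$.

Let $|e|=1$ with $e\cdot\nu\geq\frac12$, and let $y_0\in B_{1/2}$. We may assume that $\partial_e\tilde u-\tilde u\geq-\theta/4$ on $Q_1$ for all such $e$. The derivatives of the rescaled coefficients tend to zero and $D^2\tilde u$ is bounded. Hence, for large $j$,
\[
\partial_e\tilde u-\tilde u+\theta(|y-y_0|^2-t)
\]
is a supersolution in $Q_{1/2}(y_0)\cap\{\tilde u>0\}$. It is nonnegative where $\tilde u=0$ and on the parabolic boundary of $Q_{1/2}(y_0)$. Thus $\partial_e\tilde u(y_0,0)\geq0$.

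It follows that any two points $y,y'\in B_{1/2}$ of the rescaled interface satisfy $|(y-y')\cdot\nu|\leq\frac12|y-y'|$. So both conclusions hold for large $j$, a contradiction.
\end{proof}

Above the scale $\rho$ we measure the contact set by
\[
m(x,r)=\int\chi(x+ry,-r^2)e^{-|y|^2/5}\,dy .
\]
At an $\eta$-quadratic scale $r$ the rescaled contact set in $Q_{1/\eta}$ lies in $\{|q_A|\leq\eta\}$. The polynomials $q_A(\cdot,-1)$ range in a compact set that does not contain $0$. Hence, for each fixed $\kappa>0$,
\begin{equation}\label{eq:msmall}
m(x,\kappa r)\to0\quad\text{as }\eta\to0,\ \text{ uniformly over all $\eta$-quadratic scales $r$ at $x$}.
\end{equation}

The next lemma is the central estimate. We follow the projection of $u$ onto quadratic polynomials, as in \cite{ALS13}, and use a finite-dimensional analogue of Monneau's monotonicity formula \cite{Mon03}. As in Tanaka's estimate for reflected paths \cite{Tan79}, the reference point lies in the interior of the admissible set.

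\begin{lemma}[Summability of the contact set]\label{lem:carleson}
If $\eta$ is small, then for all $x\in\calI$
\[
\int_{\rho(x)}^{r_0}m(x,r)^{4/3}\,\frac{dr}r\leq C .
\]
\end{lemma}

\begin{proof}
We use affine coordinates centered at $x$ in which $a_{ij}(x)=\delta_{ij}$. This changes lengths by less than one percent. Let
\[
d\gamma=(4\pi)^{-n/2}e^{-|y|^2/4}\,dy,\qquad h(y)=\tfrac14y\otimes y-\tfrac12\mathrm{Id},\qquad\chi_r(y)=\chi(ry,-r^2),
\]
and define
\[
A(r)=r^{-2}\int(\zeta u)(ry,-r^2)\,h\,d\gamma,\qquad\mu(r)=\int\chi_r(1+|y|^2)\,d\gamma .
\]
Since $\frac34\cdot\frac{1.01}4<\frac15$, H\"older's inequality gives $m\leq C\mu^{3/4}$. It thus suffices to bound $\int\mu\,\frac{dr}r$.

As $u(0,0)=0$, Lemma \ref{lem:reg} gives $|A(r)|\leq C$. With the Euclidean Laplacian $\Delta_0$ it also gives
\[
(\partial_t-\Delta_0)(\zeta u)(z,t)=f(0,t)(\chi-1)+O(|z|+|t|^{1/2})\qquad\text{in }\R^n .
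\]
The matrix $A(r)$ is the integral of $\zeta u$ against the Hessian of the backward heat kernel, and $\int h\,d\gamma=0$. Therefore
\begin{equation}\label{eq:A}
-r\partial_rA=2f(0,-r^2)\int\chi_rh\,d\gamma+O(r).
\end{equation}
Write $f_0=f(0,0)$ and $q_A(y)=q_A(y,-1)=f_0+2A:h(y)$. For $A_*=\frac{f_0}{2n}\mathrm{Id}$ we have $q_{A_*}\geq c(1+|y|^2)$. From \eqref{eq:A} we obtain
\begin{equation}\label{eq:monneau}
-r\partial_r|A-A_*|^2=2f(0,-r^2)\int\chi_r\big(q_{A(r)}-q_{A_*}\big)\,d\gamma+O(r).
\end{equation}

Consider an interval $[r_-,r_+]\subset(\rho(x),r_0]$ with $\int_{r_-}^{r_+}\mu\,\frac{dr}r=\eta$. By \eqref{eq:A}, the oscillation of $A(\cdot)$ on it is at most $C\eta$. Since $\int q_Ah\,d\gamma=A$, the matrix belonging to an $\eta$-quadratic scale $r'$ differs from $A(r')$ by at most $C\eta$.

Let $r\in[r_-,r_+]$ and $|y|\leq r_+/(2\eta r)$. The scale $r'=r\max\{1,2\eta|y|\}$ lies in $[r,r_+]$, and $(ry,-r^2)$ belongs to the cylinder of radius $r'/\eta$. Using that $r'$ is $\eta$-quadratic we obtain
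\[
\big|r^{-2}u(ry,-r^2)-q_{A(r)}(y)\big|\leq C\eta(1+|y|^2).
\]
Hence $\chi_rq_{A(r)}\leq C\eta\chi_r(1+|y|^2)$ for these $y$. For the other $y$ we use $|q_{A(r)}|\leq C(1+|y|^2)$ and
\[
\int_0^{r_+}\int_{|y|>r_+/(2\eta r)}(1+|y|^2)\,d\gamma\,\frac{dr}r\leq C\eta^2 .
\]
Integrating \eqref{eq:monneau} and recalling $r_0\leq\eta^2$ we find
\[
|A(r_-)-A_*|^2\leq|A(r_+)-A_*|^2-c\eta+C\eta^2 .
\]
Since $A$ is bounded, there are at most $C/\eta$ consecutive intervals of this kind. This proves the lemma.
\end{proof}

\subsection{Approximation by homogeneous polynomials}

We smooth $v$ by switching off the source term at time $-r^2$, that is
\[
F_r(y)=\int K(y,z,r^2)\,v(z,-r^2)\,dV(z),
\]
where $dV$ is the Riemannian volume. By \eqref{eq:v},
\begin{equation}\label{eq:dF}
-r\partial_rF_r(y)=2r^2\int K(y,z,r^2)\,(f\chi+E)(z,-r^2)\,dV(z).
\end{equation}

\begin{lemma}[Compactness]\label{lem:comp}
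Consider a sequence of solutions, numbers $\eta_j\to0$, and scales $r_j$ that are $\eta_j$-quadratic at $x_j\in\overline B_{1/2}$. Put $S_j=S(x_j,r_j)$. Along a subsequence there is a polynomial $P\not\equiv0$ of degree at most $N$ with the following properties.
\begin{enumerate}
\item $S_j^{-1}F_{\kappa r_j}(x_j+r_j\,\cdot)\to P$ in $C^\infty_{\mathrm{loc}}(\R^n)$ for every $\kappa>0$.
\item If $y_j\to y$, $x_j+r_jy_j\in\overline{\Omega(0)}$ and $u(x_j+r_jy_j,0)=o(S_j)$, then $P(y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1:} Let $\eps_j=S_j/r_j^2$ and $v_j=\eps_j^{-1}v_{x_j,r_j}$, and let $\chi_j$ be the rescaled function $\chi$. By \eqref{eq:doub},
\[
|v_j|\leq N(1+|y|+|t|^{1/2})^N,
\]
and $v_j$ solves the rescaled heat equation with source $\eps_j^{-1}f\chi_j+o(1)$, locally uniformly. By \eqref{eq:sign} the first term is at most $C\chi_j|v_j|/|t|$. By \eqref{eq:msmall} it tends to zero in $L^q_{\mathrm{loc}}(\{t<0\})$ for all $q<\infty$.

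So $v_j$ converges locally uniformly in $\{t<0\}$ to an ancient caloric function $V$. By Liouville's theorem $V$ is a polynomial of parabolic degree at most $N$, and by \eqref{eq:sup} it is not zero. A caloric polynomial is determined by its values at $t=0$, so $P:=V(\cdot,0)\not\equiv0$.

By \eqref{eq:K}, the solutions of the rescaled heat equations with data $v_j(\cdot,-\kappa^2)$ have uniform polynomial growth. They therefore converge to $V$, smoothly for $t>-\kappa^2$. This proves (1).

\medskip
{\bf Step 2:} We turn to (2). If $\eps_j\geq c>0$, then the $v_j$ are uniformly Lipschitz in time. They then converge locally uniformly up to $t=0$, and $P(y)=0$. So assume $\eps_j\to0$.

Integrating \eqref{eq:dF} and using $f\chi\geq0$ we get $F_r\leq u(\cdot,0)+Ce^{-c/r^2}$ in $B_1$. Hence $P(y)\leq0$. Suppose that $P(y)<0$, and choose $b,\sigma\in(0,1)$ with $V<-2b$ on $\overline B_\sigma(y)\times[-\sigma,0]$.

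Let $f_0=\lim f(x_j,0)$. By Lemma \ref{lem:p} and \eqref{eq:osc}, uniformly on this cylinder,
\begin{equation}\label{eq:uj}
u_{x_j,r_j}=|t|\,(f_0+o(1))+\eps_jv_j .
\end{equation}
Put $t_j=-b\eps_j/f_0$. By \eqref{eq:uj} there are $b_j\to b$ such that $v_j\leq-b_j$ at all contact points with $t\leq t_j$. Thus, for $t\leq t_j$, the function $(v_j+b_j)_+$ is a bounded subsolution with source at most $1$.

Fix $\vartheta\in(0,\sigma)$. For large $j$ this function vanishes on $B_\sigma(y)\times\{-\vartheta\}$. We compare it with $C_\sigma\big(|z-z_0|^2+C_\sigma(t+\vartheta)\big)$ for $z_0\in B_{\sigma/2}(y)$ and find
\[
v_j(\cdot,t_j)\leq-b_j+C_\sigma^2\vartheta\qquad\text{on }B_{\sigma/2}(y).
\]
For small $\vartheta$ and large $j$, \eqref{eq:uj} now gives $u_{x_j,r_j}(\cdot,t_j)\leq\theta|t_j|$ on $B_{\sigma/2}(y)$. It also gives $u_{x_j,r_j}\leq C\eps_j\leq\theta(\sigma/4)^2$ on $\overline B_{\sigma/2}(y)\times[t_j,0]$. By Lemma \ref{lem:reg}(2), $u_{x_j,r_j}(\cdot,0)=0$ on $B_{\sigma/4}(y)$. This contradicts $x_j+r_jy_j\in\overline{\Omega(0)}$.
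\end{proof}

For $|\alpha|\leq N$ let
\[
b_\alpha(x,r)=\frac{r^{|\alpha|}}{\alpha!}\partial^\alpha F_r(x),\qquad|b|^2=\sum_{|\alpha|\leq N}b_\alpha^2 .
\]
We define the mean degree of this Taylor polynomial, its variance, and a remainder by
\[
\calN=\sum|\alpha|\frac{b_\alpha^2}{|b|^2},\qquad
\calV^2=\sum(|\alpha|-\calN)^2\frac{b_\alpha^2}{|b|^2},\qquad
\calR=\frac{r^{N+1}}{S(x,r)}\sup_{B_r(x)}|D^{N+1}F_r| .
\]
We put $\calE=\calV+\calR$. For small $\eta$ we have
\begin{equation}\label{eq:b}
cS\leq|b|\leq CS,\qquad\tfrac12\leq\calN\leq N\qquad\text{for }x\in\calI,\ \rho(x)<r\leq r_0 .
\end{equation}
The upper bound on $|b|$ follows from \eqref{eq:K} and \eqref{eq:doub}. The lower bounds follow by contradiction from Lemma \ref{lem:comp}, since the limit satisfies $P\not\equiv0$ and $P(0)=0$.

\begin{lemma}[Mean degree]\label{lem:N}
Let $0<\beta\leq\frac14$, $\kappa_0=e^{-2/\beta^2}$ and $r_1=\eta r_0$, and let $\eta$ be small depending on $\beta$. Then the following holds for $x\in\calI$, integers $k$, and $\rho(x)<s\leq R\leq r_1$.
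\begin{enumerate}
\item If $\calN(x,R)\leq k+\beta$, then $\calN(x,s)\leq k+\beta$. If $\calN(x,R)\leq k-\beta$ and $s\leq\kappa_0R$, then $\calN(x,s)\leq k-1+\beta$.
\item If $|\calN(x,\cdot)-k|\leq\beta$ on $[s,R]$, then $\int_s^R\calE(x,r)^2\frac{dr}r\leq5\beta$.
\item If $|\calN(x,s)-k|\leq\beta$, there is a hyperplane $L$ such that
\[
\dist(z,L)\leq Cs\big(\calE(x,s)+\calE(z,s)\big)
\]
for all $z\in\calI\cap B_s(x)$ with $\rho(z)<s$ and $|\calN(z,s)-k|\leq\beta$. Here $C$ does not depend on $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:sign} and \eqref{eq:doub} we have $r^2\leq C(1+|y|)^NS(x,r)$ whenever $\chi(x+ry,-r^2)=1$. Hence $m\leq C(S/r^2)^4$, that is $r^2m\leq Cm^{3/4}S$. Put $\xi(r)=m(x,r)^{3/4}+r$. Then \eqref{eq:dF} and \eqref{eq:K} give
\begin{equation}\label{eq:dF2}
r^{|\alpha|}\,|r\partial_r\partial^\alpha F_r|\leq C\xi(r)S(x,r)\qquad\text{in }B_r(x),\quad|\alpha|\leq N+1 .
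\end{equation}
Integrating this for $|\alpha|=N+1$ and using \eqref{eq:doub} we obtain
\[
\calR(x,r)\leq C\frac r{r_0}+C\int_r^{r_0}\frac r\sigma\,\xi(\sigma)\,\frac{d\sigma}\sigma .
\]
We have $m^{3/2}\leq(\sup m)^{1/6}m^{4/3}$. So Lemma \ref{lem:carleson}, \eqref{eq:msmall} and Young's inequality for convolutions in $\log r$ show that
\begin{equation}\label{eq:xi}
\sup_{(\rho(x),r_0]}\xi+\int_{\rho(x)}^{r_1}(\xi^2+\calR^2)\,\frac{dr}r\to0\qquad\text{uniformly as }\eta\to0 .
\end{equation}

By \eqref{eq:dF2} and \eqref{eq:b}, $r\partial_rb_\alpha=|\alpha|b_\alpha+O(\xi|b|)$. Therefore
\[
r\partial_r\calN=2\calV^2+O(\xi\calV)\geq\calV^2-C\xi^2 .
\]
Together with \eqref{eq:xi} this gives (2). Moreover $\calV\geq\dist(\calN,\mathbb Z)$, so $r\partial_r\calN\geq\beta^2/2$ wherever $\dist(\calN,\mathbb Z)\geq\beta$. This gives (1).

In (3) we have $1\leq k\leq N$ by \eqref{eq:b}, and we may assume $\calV(x,s)\leq\frac14$. At both $x$ and $z$,
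\[
\sum_{|\alpha|\neq k}b_\alpha^2\leq4\calV^2|b|^2 .
\]
Hence there is $\alpha$ with $|\alpha|=k-1$, independent of $z$, such that
\[
w=\frac{s^{k-1}\partial^\alpha F_s}{S(x,s)}\qquad\text{satisfies}\qquad s|\nabla w(x)|\geq c .
\]
Taylor's formula gives $|w(z)-\nabla w(x)\cdot(z-x)|\leq C\calE(x,s)$. Since $S(z,s)\leq S(x,2s)\leq CS(x,s)$, we also have $|w(z)|\leq C\calV(z,s)$. We can thus take $L=x+\nabla w(x)^\perp$.
\end{proof}

The next lemma says that near a point whose degree has dropped, the points that keep their degree are confined to codimension two.

\begin{lemma}\label{lem:split}
Given $0<\beta\leq\frac14$ and $\sigma>0$, the following holds for all sufficiently small $\eta$ and $\eps$. Let $k\leq N$ be an integer, $x\in\calI$, $\rho(x)<s\leq\eps r_1$ and $\calN(x,s)\leq k-\beta$. Let $Z$ be the set of $z\in\calI\cap B_{5s}(x)$ with $\rho(z)<\eps s$ and
\[
\calN(z,\cdot)\geq k-\beta\ \text{ on }[\eps s,s],\qquad\calN(z,\cdot)\leq k+\beta\ \text{ on }[\eps s,s/\eps].
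\]
Then $Z$ lies in the $\sigma s$-neighborhood of an affine subspace of dimension $n-2$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\eta_j,\eps_j\to0$ and fixed $k$. Let $P$ be given by Lemma \ref{lem:comp} for $x_j$ and $s_j$. The sets $(Z_j-x_j)/s_j$ converge in the Hausdorff distance to a nonempty set $Z_\infty$.

For $z\in Z_\infty$ the mean degree of $P(z+\kappa\,\cdot)$ is at least $k-\beta$ for $\kappa\leq1$, and at most $k+\beta$ for all $\kappa$. Letting $\kappa\to0$ and $\kappa\to\infty$ we see that $P(z+\cdot)$ is homogeneous of degree $k$. By Euler's identity, differences of points of $Z_\infty$ lie in the proper subspace $W=\{e:\partial_eP\equiv0\}$.

If $\dim W=n-1$, then $P=c\,((y-z)\cdot\nu)^k$ with $c\neq0$. Since $P(0)=0$ by Lemma \ref{lem:comp}(2), $P$ is homogeneous about the origin. Then $\calN(x_j,s_j)\to k$, contrary to the assumption. So $\dim W\leq n-2$, and the conclusion holds for large $j$, a contradiction.
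\end{proof}

\subsection{Covering the interface}

\begin{lemma}[Packing]\label{lem:pack}
There is $\beta\in(0,\frac14]$ such that the following holds for small $\eta$. Let $R\leq r_1$, and let $B_{s_i}(x_i)$ be finitely many disjoint balls with $s_i\leq R$, whose centers $x_i\in\calI$ lie in a ball of radius $R$. Suppose that, for some integer $k$ and all $i$, every $r\in(s_i,R]$ satisfies $r>\rho(x_i)$ and $|\calN(x_i,r)-k|\leq\beta$. Then
\[
\sum_is_i^{n-1}\leq C(n)R^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $\mu_r=\sum_{s_i\leq r}s_i^{n-1}\delta_{x_i}$. The bound
\begin{equation}\label{eq:ind}
\mu_r(B_r(z))\leq C_nr^{n-1}\qquad\text{for all }z\text{ and all }r\leq\bar r
\end{equation}
is trivial for $\bar r<\min s_i$. We assume it for some $\bar r\leq R/4$ and prove it for $2\bar r$.

Covering $B_r(z)$ by balls of radius $r/8$, and using disjointness for the radii $s_i>r/8$, we get
\begin{equation}\label{eq:rough}
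\mu_r(B_r(z))\leq C(n)r^{n-1}\qquad\text{for }r\leq8\bar r .
\end{equation}
Let $\mu$ be the restriction of $\mu_r$ to a ball of radius $r\leq2\bar r$, and let $s\leq\ell\leq2r$. Put $\calE_i(s)=\calE(x_i,s)$ for $s>s_i$, and $\calE_i(s)=0$ otherwise.

If $B_s(x_i)$ contains no other center, then $D_\mu(x_i,s)=0$. Otherwise all centers $x_j$ in this ball have $s_j<s$, and Lemma \ref{lem:N}(3) gives
\[
D_\mu(x_i,s)\leq Cs^{1-n}\sum_{x_j\in B_s(x_i)}\big(\calE_i(s)^2+\calE_j(s)^2\big)\,\mu(\{x_j\}).
\]
We sum over $x_i$ and use \eqref{eq:rough} at the scales $s$ and $2\ell$. With Lemma \ref{lem:N}(2) this yields
\[
\int_{B_\ell(z)}\int_0^\ell D_\mu\,\frac{ds}s\,d\mu\leq C\,\mu_\ell(B_{2\ell}(z))\,\sup_i\int_0^R\calE_i^2\,\frac{ds}s\leq C\beta\,\ell^{n-1}.
\]
For small $\beta$, Theorem \ref{thm:reif}(1) gives \eqref{eq:ind} for $2\bar r$. By induction \eqref{eq:ind} holds for $\bar r=R/4$, and \eqref{eq:rough} with $r=R$ is the claim.
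\end{proof}

\begin{proposition}\label{prop:cover}
If $\omega$ is sufficiently small, then $\calI$ is rectifiable. For $0<\ell\leq R\leq1$ its intersection with any ball of radius $R$ can be covered by $C(r_0)(R/\ell)^{n-1}$ balls of radius $\ell$.
\end{proposition}

\begin{proof}
We fix the parameters in the following order. First, $\sigma=\sigma(n)\in(0,1)$ is chosen as in Step 2 below, and $\beta$ is given by Lemma \ref{lem:pack}. Next, $\eta$ is so small that all previous lemmas apply. Then $\eps\leq\min\{\sigma,c_\eta\}$ is so small that Lemma \ref{lem:split} applies. Finally, $\omega\leq\min\{\eta^2,c_\eta\}$. From now on constants other than $C(n)$ may depend on $\beta$, $\eta$ and $\eps$.

For $0\leq k\leq N$ and $R\leq\eps r_1$ let
\[
X_k(R)=\big\{x\in\calI:\ \calN(x,r)\leq k+\beta\ \text{ for all }r\in(\rho(x),R/\eps]\big\}.
\]
These sets grow as $R$ decreases, and $X_N(R)=\calI$. Fix $\ell\leq\eps r_1$. Let $\Theta_k$ be the smallest number such that, for all $R\in[\ell,\eps r_1]$, the part of $X_k(R)$ in any ball of radius $R$ can be covered by at most $\Theta_k(R/\ell)^{n-1}$ balls of radius $\ell$. Clearly $\Theta_k<\infty$. We bound $\Theta_k$ independently of $\ell$ by induction on $k$.

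\medskip
{\bf Step 1:} By \eqref{eq:b}, a point $x\in X_0(R)$ has $\rho(x)\geq R$. By Lemma \ref{lem:rho}, $\calI\cap B_{c_\eta R}(x)$ lies on a $1$-Lipschitz graph. Hence $\Theta_0\leq C$.

\medskip
{\bf Step 2:} Let $k\geq1$ and let $X$ be the part of $X_k(R)$ in a ball of radius $R$. For $x\in X$ let $s(x)$ be the smallest $s\in[\ell,R]$ such that
\[
r>\rho(x)\quad\text{and}\quad\calN(x,r)>k-\beta\qquad\text{for all }r\in(s,R].
\]
If $s(x)>\ell$, then either $\rho(x)\geq s(x)$, or $\rho(x)<s(x)$ and $\calN(x,s(x))\leq k-\beta$. In both cases, by Lemma \ref{lem:N}(1),
\begin{equation}\label{eq:drop}
x\in X_{k-1}(\eps\kappa_0s(x)).
\end{equation}
By Vitali's lemma there are $x_i\in X$, with $s_i=s(x_i)$, such that the balls $B_{s_i}(x_i)$ are disjoint and the balls $B_{5s_i}(x_i)$ cover $X$. By Lemma \ref{lem:pack}, $\sum s_i^{n-1}\leq C(n)R^{n-1}$. We divide the points $z\in X\cap B_{5s_i}(x_i)$ into two classes.

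\smallskip
{\bf Case 1:} $s(z)\geq\eps s_i$. Put $R'=\eps^2\kappa_0s_i$. If $R'\leq\ell$, then $C$ balls of radius $\ell$ cover all of $B_{5s_i}(x_i)$. Otherwise these points lie in $X_{k-1}(R')$ by \eqref{eq:drop}. In either event they can be covered by $C(1+\Theta_{k-1})(s_i/\ell)^{n-1}$ balls of radius $\ell$.

\smallskip
{\bf Case 2:} $s(z)<\eps s_i$. If such a point exists, then $\eps s_i>\ell$ and $\rho(z)<\eps s_i\leq c_\eta s_i$. Lemma \ref{lem:rho} then excludes $\rho(x_i)\geq s_i$. Hence $\rho(x_i)<s_i$ and $\calN(x_i,s_i)\leq k-\beta$.

By Lemma \ref{lem:split} these points lie in $C(n)\sigma^{2-n}$ balls of radius $\sigma s_i\in[\ell,R]$. They belong to $X_k(\sigma s_i)$, so they can be covered by $C(n)\sigma\Theta_k(s_i/\ell)^{n-1}$ balls of radius $\ell$.

\smallskip
Summing over $i$ we obtain
\[
\Theta_k\leq C(1+\Theta_{k-1})+C(n)\sigma\,\Theta_k .
\]
We choose $\sigma$ such that $C(n)\sigma\leq\frac12$. This gives $\Theta_N\leq C$, and the covering statement follows.

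\medskip
{\bf Step 3:} By Lemma \ref{lem:rho}, the set $\{\rho>0\}$ is covered by countably many Lipschitz graphs. By Lemma \ref{lem:N}(1), the set $\{\rho=0\}$ is a countable union of closed sets
\[
X=\big\{x\in\calI:\ \rho(x)=0,\ |\calN(x,r)-k|\leq\beta\text{ for all }r\leq r_1/j\big\}.
\]
By Step 2, the measure $\mu=\calH^{n-1}|_X$ satisfies $\mu(B_r(z))\leq C(r_0)r^{n-1}$. As in the proof of Lemma \ref{lem:pack}, items (2) and (3) of Lemma \ref{lem:N} give
\[
\int\int_0^{r_1/j}D_\mu\,\frac{ds}s\,d\mu\leq C(r_0)\int\int_0^{r_1/j}\calE^2\,\frac{ds}s\,d\mu<\infty .
\]
By Theorem \ref{thm:reif}(2), $X$ is rectifiable.
\end{proof}

For the continuity in time we need one more fact.

\begin{lemma}\label{lem:lower}
Let $\omega$ be sufficiently small, $x\in\overline B_{1/2}$ and $r\leq r_0$. If $B_r(x)\subset\Omega(0)$, then $\sup_{B_r(x)}u(\cdot,0)\geq cr^N$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\omega\to0$ along which the supremum is $o(r_j^N)$. Since $N\geq2$, the functions $u_{x_j,r_j}$ converge to an ancient solution $U$ with $U(\cdot,0)=0$ in $B_1$. By \eqref{eq:nondeg}, Lemma \ref{lem:ancient} applies at the origin, and its second case is impossible. So $U$ is a polynomial, and $r_j$ is $\eta_j$-quadratic at $x_j$ for some $\eta_j\to0$. As $r_j^N\leq NS_j$, Lemma \ref{lem:comp}(2) gives $P=0$ on $B_1$. This contradicts $P\not\equiv0$.
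\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Take $T$ as the base time. Call $x\in\Gamma$ \emph{flat} if
\[
\sup_{Q_r(x)}\Big|u-\sum_{j\leq k}p_j\Big|=O(r^k)\quad\text{as }r\to0,\qquad\text{for every }k .
\]
This notion does not depend on the coordinates. By Lemma \ref{lem:p} and Proposition \ref{prop:uc}, in each local setting either all points of $B_{1/2}$ are flat or none is. Since $\Gamma$ is connected, the same alternative of Proposition \ref{prop:uc} holds around every point.

\medskip
{\bf Case 1:} The first alternative holds. Since $p\geq c|t|$, the solution is positive shortly before $T$ and vanishes at $T$. By \eqref{eq:forward} it vanishes shortly after $T$. All of this is locally uniform in space, so $T$ is a collapse time. In particular $\partial\Omega(t)\cap\Gamma'=\emptyset$ for $t$ near $T$, and there is nothing more to prove.

\medskip
{\bf Case 2:} The second alternative holds. By compactness of $\Gamma'$ it suffices to argue in the ball $B_{1/4}$ of one local setting. There \eqref{eq:doub} holds with a common $N$ for all base times near $T$. This determines $\omega$. Since $f$ is continuous at $T$, \eqref{eq:osc} holds with a common $r_0$ for all base times in a neighborhood $J'$ of $T$. Proposition \ref{prop:cover} now gives item (1).

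Let $t_1<t_2$ in $J'$, with $h=t_2-t_1$ small, and put $r=C_3h^{1/N}$. Let $x\in B_{1/4}$ have distance at least $r$ from $\partial\Omega(t_1)\cup\partial\Omega(t_2)$. We claim that $x\notin\Omega(t_1)\triangle\Omega(t_2)$ if $C_3$ is large.

If $x\notin\Omega(t_1)$, then $u(\cdot,t_1)=0$ in $B_r(x)$, and $x\notin\Omega(t_2)$ by \eqref{eq:forward}. If $x\in\Omega(t_1)$, then Lemmas \ref{lem:lower} and \ref{lem:reg} give
\[
\sup_{B_r(x)}u(\cdot,t_2)\geq cr^N-Ch>0,
\]
and so $x\in\Omega(t_2)$. By item (1) the remaining points of $B_{1/4}$ form a set of measure at most $Cr$. This proves \eqref{eq:holder} with $\gamma=1/N$.

\medskip
Finally, let $f$ be continuous. The uniformity of item (1) follows by compactness. By the definition in Case 1, and by \eqref{eq:holder} in Case 2, every $T\in J$ has a neighborhood that contains no collapse time other than possibly $T$. \qed

\section{The Cauchy problem and the mass conserving problem}\label{sec:cell}

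We first observe that the oscillations found in \cite{LNRV24} for the classical problem can occur only at the initial time.

\begin{corollary}
Let $u_0$ be a finite nonnegative measure on $\R^n$. Let $u$ solve \eqref{eq:ob} in $\R^n\times(0,\infty)$ with $f=1$ and $u(\cdot,t)\leq e^{t\Delta}u_0$. Then on every compact subinterval of $(0,\infty)$ the interfaces $\partial\Omega(t)$ are rectifiable, $\calH^{n-1}(\partial\Omega(t))$ is bounded, and $t\mapsto|\Omega(t)|$ is H\"older continuous.
\end{corollary}

\begin{proof}
We have $u\to0$ as $|x|\to\infty$, locally uniformly in $t>0$. By \eqref{eq:nondeg} the sets $\Omega(t)$ are locally uniformly bounded. So there is no collapse time, and Theorem \ref{thm:main} applies.
\end{proof}

We now turn to \eqref{eq:cell1}--\eqref{eq:cell2}. By \cite{LNRV21}, for every nonnegative $u_0\in L^2(\Gamma)$ with positive mass there is a unique solution. It conserves mass, and for $t>0$ it is locally in $W^{2,1}_q$ for all $q<\infty$. Limits of $\lambda$ are understood as essential limits.

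\begin{theorem}\label{thm:cell}
Let $\Gamma$ be a closed connected real analytic surface, let $g$ be real analytic and not constant, and let $u_0\in L^2(\Gamma)$ be nonnegative with positive mass. Then the following holds for every $T>0$.
\begin{enumerate}
\item The limit $\lambda(T-)$ exists and $\partial\Omega(T)\subset\{g\leq\lambda(T-)\}$. The interface $\partial\Omega(T)$ is rectifiable and has locally finite length in $\{g<\lambda(T-)\}$. In particular $\calH^2(\partial\Omega(T))=0$.
\item Suppose that $g<\lambda(T-)$ on $\{u(\cdot,T)=0\}$. Then, in a two-sided neighborhood of $T$, the total length of $\partial\Omega(t)$ is bounded, $\Omega(t)$ is H\"older continuous in measure, and $\lambda$ is H\"older continuous.
\end{enumerate}
\end{theorem}

\begin{remark}
The right-hand side of \eqref{eq:cell1} degenerates on the curve $\{g=\lambda(T-)\}$. We do not show that the total length is finite if the interface touches this curve.
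\end{remark}

To apply Theorem \ref{thm:main} we must first exclude oscillations of the multiplier. We do this by quantifying the $L^1$-contraction principle of \cite{LNRV21}. Put $\alpha=1/\lambda$, which is bounded by \eqref{eq:cell2}.

\begin{lemma}\label{lem:bv}
The function $M(t)=\int_\Gamma(\partial_tu)_+$ is essentially nonincreasing, and $\alpha(T-)$ exists for every $T>0$.
\end{lemma}

\begin{proof}
We work on a compact interval of positive times. For $h>0$ let
\[
w=u(\cdot,t+h)-u(\cdot,t),\qquad a=\alpha(t+h)-\alpha(t).
\]
By Lemma \ref{lem:reg}(1), $|w|\leq Ch$. By mass conservation, $M_h:=\int w_+=\int w_-$. Hence both $\{w>0\}$ and $\{w<0\}$ have measure at least $cM_h/h$.

By \eqref{eq:cell2} we have $\partial_tu-\Delta u\geq\alpha g-1$, with equality where $u>0$. So $(\partial_t-\Delta)w\leq ag$ on $\{w>0\}$, and the reverse inequality holds on $\{w<0\}$. Kato's inequality gives
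\[
\frac d{dt}M_h\leq\min\Big\{a\int_{\{w>0\}}g,\ -a\int_{\{w<0\}}g\Big\}\leq-c\,\frac{|a|}h\,M_h .
\]
For almost every $t$ we have $M_h(t)/h\to M(t)$ as $h\to0$. Thus $M$ is essentially nonincreasing. Moreover, for almost all $t_1<t_2$ with $M(t_2)>0$, the essential variation of $\alpha$ on $(t_1,t_2)$ is at most $C\log\big(M(t_1)/M(t_2)\big)$. This proves the claim if $M(T-)>0$.

If $M(T-)=0$, then $\partial_tu\to0$ in $L^1(\Gamma)$ as $t\uparrow T$. Take $0\leq\psi\in C_c^\infty(\Omega(T))$ with $\psi\not\equiv0$. For almost all $t$ near $T$,
\[
\alpha(t)\int g\psi=\int\big(\psi\,\partial_tu-u\Delta\psi+\psi\big),
\]
and the right-hand side converges as $t\uparrow T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cell}]
Write $\alpha_-=\alpha(T-)$. After a change on a null set, $\alpha$ is continuous from the left at $T$.

\medskip
{\bf Step 1:} Near a point with $\alpha_-g>1$ we have $\partial_tu-\Delta u\geq c>0$ shortly before $T$. Hence $u(\cdot,T)>0$ at that point.

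Near a point with $\alpha_-g<1$ we apply Theorem \ref{thm:main} with $f=1-\alpha g$ and $J=(T-h,T]$. The remaining set $\{\alpha_-g=1\}$ is a proper analytic subset of $\Gamma$, so it lies in a countable union of smooth curves. This proves (1).

\medskip
{\bf Step 2:} Under the hypothesis of (2) there is $\lambda'<\lambda(T-)$ such that the compact set $Z=\{u(\cdot,T)=0\}$ lies in $\{g<\lambda'\}$. Finitely many components $D_i$ of this open set cover $Z$. For $t$ near $T$ the function $u(\cdot,t)$ is positive outside a fixed compact subset of $\bigcup D_i$.

No $D_i$ is contained in $Z$. Otherwise it would be open and closed, hence equal to $\Gamma$, and the mass would vanish. So $T$ is not a collapse time on any $D_i$. Theorem \ref{thm:main} with $J=(T-h,T]$ gives $|\Omega(t)\triangle\Omega(T)|\to0$ as $t\uparrow T$. In particular $\lambda(T-)=\fint_{\Omega(T)}g$.

\medskip
{\bf Step 3:} We show that $\alpha_+:=\operatorname*{ess\,lim\,sup}_{t\downarrow T}\alpha(t)\leq\alpha_-$. Let
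\[
\Psi(a)=\int_{\Omega(T)}\big(\Delta u(\cdot,T)+ag-1\big)_+ .
\]
The function $\Delta u$ is bounded, and it is continuous in $\{u>0\}$. We let $t\uparrow T$ in $\int\partial_tu=0$ and in $M(t)$. By Step 2 and dominated convergence,
\[
\int_{\Omega(T)}\big(\Delta u(\cdot,T)+\alpha_-g-1\big)=0,\qquad M(T-)=\Psi(\alpha_-).
\]
The first identity implies $\Psi(a)>\Psi(\alpha_-)$ for $a>\alpha_-$. By Fatou's lemma and Lemma \ref{lem:bv},
\[
\Psi(\alpha_+)\leq M(T+)\leq\Psi(\alpha_-).
\]
Hence $\alpha_+\leq\alpha_-$.

\medskip
{\bf Step 4:} By Step 3, Assumption \ref{ass} holds on $D_i\times(T-h,T+h)$ for small $h$, after changing $\alpha$ on a null set. By \eqref{eq:forward}, the continuity of $u$ and $\calH^2(\partial\Omega(T))=0$, we have $|\Omega(t)\triangle\Omega(T)|\to0$ also as $t\downarrow T$. So $\lambda(t)=\fint_{\Omega(t)}g$ is continuous at $T$.

Theorem \ref{thm:main} now applies with $J=(T-h,T+h)$. It gives the bound on the length and the H\"older continuity of $\Omega$, and hence of $\lambda$.
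\end{proof}

\begin{thebibliography}{99}

\bibitem{ALS13} J.~Andersson, E.~Lindgren and H.~Shahgholian. Optimal regularity for the no-sign obstacle problem. \emph{Comm. Pure Appl. Math.} 66 (2013), 245--262.

\bibitem{AT15} J.~Azzam and X.~Tolsa. Characterization of $n$-rectifiability in terms of Jones' square function: Part II. \emph{Geom. Funct. Anal.} 25 (2015), 1371--1412.

\bibitem{BK74} H.~Brezis and D.~Kinderlehrer. The smoothness of solutions to nonlinear variational inequalities. \emph{Indiana Univ. Math. J.} 23 (1974), 831--844.

\bibitem{Caf81} L.~A.~Caffarelli. A remark on the Hausdorff measure of a free boundary, and the convergence of coincidence sets. \emph{Boll. Un. Mat. Ital. A (5)} 18 (1981), 109--113.

\bibitem{Caf98} L.~A.~Caffarelli. The obstacle problem revisited. \emph{J. Fourier Anal. Appl.} 4 (1998), 383--402.

\bibitem{CPS04} L.~Caffarelli, A.~Petrosyan and H.~Shahgholian. Regularity of a free boundary in parabolic potential theory. \emph{J. Amer. Math. Soc.} 17 (2004), 827--869.

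\bibitem{EKM25} M.~Engelstein, I.~Kim and S.~Munoz. Regularity of the free boundary for the supercooled Stefan problem in arbitrary dimensions. arXiv:2512.10136.

\bibitem{EFV06} L.~Escauriaza, F.~J.~Fern\'andez and S.~Vessella. Doubling properties of caloric functions. \emph{Appl. Anal.} 85 (2006), 205--223.

\bibitem{FRS24} A.~Figalli, X.~Ros-Oton and J.~Serra. The singular set in the Stefan problem. \emph{J. Amer. Math. Soc.} 37 (2024), 305--389.

\bibitem{FNV26} S.~Flores Sep\'ulveda, B.~Niethammer and J.~J.~L.~Vel\'azquez. On the shape of the positivity region for a free boundary problem describing cell polarization. arXiv:2605.03553.

\bibitem{FS18} M.~Focardi and E.~Spadaro. On the measure and the structure of the free boundary of the lower dimensional obstacle problem. \emph{Arch. Ration. Mech. Anal.} 230 (2018), 125--184.

\bibitem{Hsu99} E.~P.~Hsu. Estimates of derivatives of the heat kernel on a compact Riemannian manifold. \emph{Proc. Amer. Math. Soc.} 127 (1999), 3739--3744.

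\bibitem{HJ24} Y.~Huang and W.~Jiang. The nodal sets of solutions to parabolic equations. arXiv:2406.05877.

\bibitem{LY86} P.~Li and S.-T.~Yau. On the parabolic kernel of the Schr\"odinger operator. \emph{Acta Math.} 156 (1986), 153--201.

\bibitem{Lin91} F.-H.~Lin. Nodal sets of solutions of elliptic and parabolic equations. \emph{Comm. Pure Appl. Math.} 44 (1991), 287--308.

\bibitem{LM15} E.~Lindgren and R.~Monneau. Pointwise regularity of the free boundary for the parabolic obstacle problem. \emph{Calc. Var. Partial Differential Equations} 54 (2015), 299--347.

\bibitem{LNRV21} A.~Logioti, B.~Niethammer, M.~R\"oger and J.~J.~L.~Vel\'azquez. A parabolic free boundary problem arising in a model of cell polarization. \emph{SIAM J. Math. Anal.} 53 (2021), 1214--1238.

\bibitem{LNRV23} A.~Logioti, B.~Niethammer, M.~R\"oger and J.~J.~L.~Vel\'azquez. Qualitative properties of solutions to a mass-conserving free boundary problem modeling cell polarization. \emph{Comm. Partial Differential Equations} 48 (2023), 1065--1101.

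\bibitem{LNRV24} A.~Logioti, B.~Niethammer, M.~R\"oger and J.~J.~L.~Vel\'azquez. Interface behavior for the solutions of a mass conserving free boundary problem modeling cell polarization. arXiv:2402.03034.

\bibitem{MR26} A.~Mart\'inez and X.~Ros-Oton. Dimension of the singular set in the parabolic obstacle problem. arXiv:2603.06352.

\bibitem{Mon03} R.~Monneau. On the number of singularities for the obstacle problem in two dimensions. \emph{J. Geom. Anal.} 13 (2003), 359--389.

\bibitem{NV17} A.~Naber and D.~Valtorta. Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps. \emph{Ann. of Math.} 185 (2017), 131--227.

\bibitem{NRV20} B.~Niethammer, M.~R\"oger and J.~J.~L.~Vel\'azquez. A bulk-surface reaction-diffusion system for cell polarization. \emph{Interfaces Free Bound.} 22 (2020), 85--117.

\bibitem{NRV26} B.~Niethammer, M.~R\"oger and J.~J.~L.~Vel\'azquez. Localization properties of a free boundary problem for cell polarization. arXiv:2609.20609.

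\bibitem{Poo96} C.-C.~Poon. Unique continuation for parabolic equations. \emph{Comm. Partial Differential Equations} 21 (1996), 521--539.

\bibitem{Sha03} H.~Shahgholian. Analysis of the free boundary for the $p$-parabolic variational problem $(p\geq2)$. \emph{Rev. Mat. Iberoamericana} 19 (2003), 797--812.

\bibitem{Tan79} H.~Tanaka. Stochastic differential equations with reflecting boundary condition in convex regions. \emph{Hiroshima Math. J.} 9 (1979), 163--177.

\bibitem{Wei99} G.~S.~Weiss. Self-similar blow-up and Hausdorff dimension estimates for a class of parabolic free boundary problems. \emph{SIAM J. Math. Anal.} 30 (1999), 623--644.

\end{thebibliography}

\end{document}
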